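\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\title[Polynomial Carleson operators with rough kernels]{Dimension-free $L^p$ estimates for polynomial Carleson operators with rough kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

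\begin{abstract}
We prove that the polynomial Carleson operator with kernel $\Omega(y/|y|)|y|^{-d}$ is bounded on $L^p(\R^d)$, $1<p<\infty$, whenever $\Omega$ has mean zero and lies in the Hardy space $H^1(S^{d-1})$, in particular whenever it lies in $L\log L(S^{d-1})$. For even kernels this appears to be new already for bounded $\Omega$, linear phases and $d=p=2$. If $\Omega\in L^q(S^{d-1})$ with $q>1$, the constant does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $d\ge2$ and $D\ge1$, and let $\cP$ be the space of real polynomials on $\R^d$ of degree at most $D$. Let $\sigma$ be the uniform probability measure on $S^{d-1}$. For $\Omega\in L^1(S^{d-1})$ with mean zero, the polynomial Carleson operator is
\begin{equation}\label{eq:C}
\cC_\Omega f(x)=\sup_{P\in\cP}\ \sup_{0<\varepsilon<R<\infty}\left|\int_{S^{d-1}}\Omega(\theta)\int_\varepsilon^R e^{iP(r\theta)}f(x-r\theta)\,\frac{dr}{r}\,d\sigma(\theta)\right|.
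\end{equation}
Apart from division by the area of the sphere, the expression inside the absolute value is
\[
\int_{\varepsilon<|y|<R}e^{iP(y)}\,\frac{\Omega(y/|y|)}{|y|^d}\,f(x-y)\,dy .
\]

If only $P=0$ is allowed, \eqref{eq:C} is the maximal truncation of a rough singular integral. Calder\'on and Zygmund \cite{CZ} showed by the method of rotations that it is bounded on $L^p$, $1<p<\infty$, when the odd part of $\Omega$ is integrable and the even part is in $L\log L$. The logarithm cannot be weakened \cite{WZ}, but $L\log L$ can be enlarged to the Hardy space $H^1(S^{d-1})$, see \cite{Co,RW,FP}.

The theory with phases was developed for regular kernels. For $D=1$ the boundedness of $\cC_\Omega$ is due to Carleson \cite{Ca} and Hunt \cite{Hu} on the line, and to Sj\"olin \cite{Sj} in higher dimensions. Stein conjectured that it holds for every $D$. Stein and Wainger \cite{SW} treated polynomials without linear terms. The conjecture was proved by Lie \cite{Lie} on the line and by Zorin-Kranich \cite{ZK} in all dimensions, for H\"older continuous kernels. We shall use the following special case of \cite[Theorem 1.1]{ZK}.

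\begin{thmA}
If $\Omega\in C^\infty(S^{d-1})$ has mean zero, then $\cC_\Omega$ is bounded on $L^p(\R^d)$ for $1<p<\infty$. This includes the case $d=1$, $\Omega(\pm1)=\pm1$.
\end{thmA}

It is natural to ask whether the two theories combine. For odd $\Omega\in L^1$ they do, because rotations reduce \eqref{eq:C} to the line. For even $\Omega$ the classical argument writes the singular integral as $T=-\sum_j(TR_j)R_j$, where $R_j$ are the Riesz transforms and $TR_j$ are odd. This breaks down for \eqref{eq:C}, since the inner transform would have to act on $e^{iP}f$ with $P$ depending on the point where the outer one is evaluated.

The results we know for even rough kernels avoid the supremum over linear phases. A fixed polynomial phase was studied by Lu and Zhang \cite{LZ} and, at the endpoint $p=1$, by Chen and Ji \cite{CJ}. Ding and Liu \cite{DL} extended the Stein--Wainger theorem, in which linear terms are excluded, to $\Omega\in H^1$. For the related problem of singular Radon transforms, Becker obtained bounds for mollified kernels that grow logarithmically with the Lipschitz constant \cite{Be1}, and bounds on paraboloids for frequencies in certain subspaces \cite{Be2}. To our knowledge, the boundedness of $\cC_\Omega$ has remained open for even $\Omega\in L^\infty(S^1)$, even when $D=1$ and $p=2$.

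In this paper we answer the question in all dimensions, for all degrees and for all $1<p<\infty$. Our first result has a dimension-free constant.

\begin{theorem}\label{thm1}
Let $p\in(1,\infty)$ and $q\in(1,\infty]$. There is a constant $A(p,q,D)$, independent of $d$, such that
\[
\|\cC_\Omega f\|_{L^p(\R^d)}\le A(p,q,D)\,\|\Omega\|_{L^q(\sigma)}\,\|f\|_{L^p(\R^d)}
\]
for all $\Omega\in L^q(S^{d-1})$ with mean zero and all $f\in L^p(\R^d)$.
\end{theorem}

If the constant may depend on $d$, the assumption on $\Omega$ can be relaxed.

\begin{theorem}\label{thm2}
Let $p\in(1,\infty)$. There is a constant $B(p,d,D)$ such that
\[
\|\cC_\Omega f\|_{L^p(\R^d)}\le B(p,d,D)\,\|\Omega\|_{H^1(S^{d-1})}\,\|f\|_{L^p(\R^d)}
\]
for all $\Omega\in H^1(S^{d-1})$ with mean zero and all $f\in L^p(\R^d)$.
\end{theorem}

For odd $\Omega$ the inner integral in \eqref{eq:C} may be replaced by one half of the integral over $\varepsilon<|r|<R$. Hence Theorem A with $d=1$ and Minkowski's inequality handle the odd part, and we recover the whole Calder\'on--Zygmund class.

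\begin{cor}
Suppose that $\Omega\in L^1(S^{d-1})$ has mean zero and that its even part belongs to $H^1(S^{d-1})$, for instance to $L\log L(S^{d-1})$. Then $\cC_\Omega$ is bounded on $L^p(\R^d)$ for all $1<p<\infty$.
\end{cor}

By \cite{WZ}, the class $L\log L$ cannot be replaced here by $L(\log L)^\alpha$ for any $\alpha<1$. We make no claim about $p=1$.

\subsection{Structure of the paper and our methods}
Our starting point is the work of Kucharski, Wr\'obel and Zienkiewicz \cite{KWZ} on maximal Riesz transforms. They average over $SO(d)$, and they reach even kernels through the complex method of rotations of Iwaniec and Martin \cite{IM}, in which planes take the place of lines. A representation by operators on planes involves no composition of singular integrals, so it survives the supremum over phases. The proof has four steps.

The first step, in Section \ref{sec:av}, is an averaging formula. Every mean zero $\Omega\in L^q$ is an average over $SO(d)$ of mean zero functions on great circles. The mean zero condition is arranged by inverting an operator whose spectral gap is uniform in $d$. This reduces Theorem \ref{thm1} to the plane.

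The second step, in Section \ref{sec:rot}, is a variant of the method of rotations in which linear maps replace rotations. The part of $\Omega$ that oscillates at frequency $N$ is an average of linear images of one smooth kernel, so Theorem A bounds its Carleson operator uniformly in $N$. These parts cannot yet be summed, and the remaining task is to gain a power of $N$. The gain comes from the fact that the product of such a kernel with a typical translate of itself correlates with no polynomial phase. This is checked in the Appendix.

The third step, in Section \ref{sec:fa}, concerns a single phase. We factor the truncated operator, up to an error, as an average applied to the full operator. This is the form of the factorization in \cite{KWZ} that is available for rough kernels, and it goes back to Duoandikoetxea and Rubio de Francia \cite{DR}. We also use the $TT^*$ argument of \cite{SW}. The outcome is an exponential tail estimate with a small constant.

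The last step, in Section \ref{sec:re}, restricts the supremum to polynomially many phases at each point, so that the exponential tails can be added. Here we follow the plan of Carleson's original proof \cite{Ca}: phases are selected according to the size of local Fourier coefficients, and a Marcinkiewicz integral controls the errors.

\subsection{Notation}
We collect the conventions and standard facts used below.
\begin{enumerate}
\item We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $D$ and on cut-off functions fixed once and for all. Further dependence is shown by subscripts.

\item It is enough to prove the $L^p$ estimates for $f\in C_c(\R^d)$. Indeed, when the truncation parameters stay in a compact set, our operators are dominated by convolutions with integrable functions. Suprema over $\cP$ may be taken over polynomials with rational coefficients.

\item An atom is a mean zero function supported in a cap $B\subset S^{d-1}$ and bounded by $\sigma(B)^{-1}$. Every mean zero $\Omega\in H^1(S^{d-1})$ is a sum $\sum c_j\Omega_j$ of multiples of atoms with $\sum|c_j|\lesssim_d\|\Omega\|_{H^1}$. The spaces $L^q$, $q>1$, and $L\log L$ embed continuously in $H^1$. See \cite{CW,RW}.

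\item Squares in $\R^2$ have sides parallel to the axes. We write $\ell(Q)$ for the side length, $cQ$ for the closed concentric dilate and $\langle g\rangle_Q$ for the average of $g$ over $Q$. We put $B_k(x)=x+[-2^k,2^k]^2$.

\item $M$ is the uncentered Hardy--Littlewood maximal operator on $\R^2$. For a function $K$ on $\R^2$ and $k\in\Z$ we put $K_k(x)=2^{-2k}K(2^{-k}x)$.

\item A test function for a square $Q$ is a function $\varphi$ on $Q$ with $|\varphi|\le1$ and Lipschitz constant at most $1/\ell(Q)$. We set
\[
[g]_Q=\sup\{|\langle g\varphi\rangle_Q|:\ \varphi\text{ is a test function for }Q\}.
\]

\item For a polynomial $P\in\cP$ on $\R^2$ let $\|P\|_Q=\sup_{y,y'\in Q}|P(y)-P(y')|$ and $\|P\|_{x,k}=\|P\|_{B_k(x)}$. Equivalence of norms on finite dimensional spaces and scaling give
\begin{equation}\label{eq:poly}
\|P\|_{7Q}\lesssim\|P\|_Q,\qquad \|P\|_{x,k}\lesssim2^{k-l}\|P\|_{x,l}\quad(k\le l).
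\end{equation}
The van der Corput estimate \cite[Proposition 2.1]{SW} states that
\begin{equation}\label{eq:vdc}
[e^{iP}]_Q\lesssim\|P\|_Q^{-1/D}.
\end{equation}
\end{enumerate}

\section{Averaging}\label{sec:av}

In this section we reduce Theorem \ref{thm1} to the plane. We regard $\R^2$ as the span of the first two coordinate vectors of $\R^d$, so that $S^1\subset S^{d-1}$. Let $\mu$ be the Haar probability measure on $SO(d)$.

\begin{pro}\label{pro:av}
Let $d\ge3$, $1<q\le2$, and let $\Omega\in L^q(S^{d-1})$ have mean zero. There is a measurable family of mean zero functions $\Omega_U\in L^q(S^1)$, $U\in SO(d)$, such that
\begin{equation}\label{eq:av}
\int_{S^{d-1}}\Omega F\,d\sigma=\int_{SO(d)}\int_{S^1}\Omega_U(\theta)F(U\theta)\,d\sigma(\theta)\,d\mu(U)
\end{equation}
for all continuous $F$, and
\begin{equation}\label{eq:avnorm}
\int_{SO(d)}\|\Omega_U\|_{L^q(S^1)}\,d\mu(U)\lesssim_q\|\Omega\|_{L^q(S^{d-1})}.
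\end{equation}
\end{pro}

\begin{proof}
Let $A_\alpha g(x)$ be the mean of $g$ over $\{y\in S^{d-1}:x\cdot y=\cos\alpha\}$, and let $\Pi=\frac1{2\pi}\int_0^{2\pi}A_\alpha\,d\alpha$. For $g\in L^q(S^{d-1})$ put
\[
g_U(\theta)=g(U\theta)-\int_{S^1}g(U\theta')\,d\sigma(\theta'),\qquad\theta\in S^1.
\]
This function has mean zero, and $\int\|g_U\|_q\,d\mu(U)\le2\|g\|_q$. Since $d\ge3$, the pair $(U\theta,U\theta')$ is uniformly distributed among pairs of unit vectors with inner product $\theta\cdot\theta'$. Therefore
\[
\int_{SO(d)}\int_{S^1}g_U(\theta)F(U\theta)\,d\sigma(\theta)\,d\mu(U)=\int_{S^{d-1}}(g-\Pi g)F\,d\sigma .
\]
It remains to solve $g-\Pi g=\Omega$ with $\|g\|_q\lesssim_q\|\Omega\|_q$.

Let $\nu=(d-2)/2$. By the Funk--Hecke formula, $A_\alpha$ multiplies spherical harmonics of degree $k$ by $C_k^\nu(\cos\alpha)/C_k^\nu(1)$, where the Gegenbauer polynomials satisfy
\[
C_k^\nu(\cos\alpha)=\sum_{j=0}^k\frac{(\nu)_j(\nu)_{k-j}}{j!\,(k-j)!}\,e^{i(k-2j)\alpha},\qquad C_k^\nu(1)=\frac{(2\nu)_k}{k!}.
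\]
Hence the eigenvalue of $\Pi$ is $0$ for odd $k$. For $k=2j\ge2$ it equals
\[
\frac{(\nu)_j^2\,(2j)!}{(j!)^2\,(2\nu)_{2j}}=\frac{(\nu)_j}{(\nu+\frac12)_j}\binom{2j}{j}4^{-j}\le\frac12 .
\]
So the operator $g\mapsto\Pi^ng-\int g\,d\sigma$ has norm at most $2^{-n}$ on $L^2$ and at most $2$ on $L^1$. By the Riesz--Thorin theorem, $\|\Pi^n\Omega\|_q\le2^{1-2n/q'}\|\Omega\|_q$. We may thus take $g=\sum_{n\ge0}\Pi^n\Omega$ and $\Omega_U=g_U$.
\end{proof}

Apply \eqref{eq:av} with $F(\theta)=\int_\varepsilon^Re^{iP(r\theta)}f(x-r\theta)\,dr/r$. The restriction of $P\circ U$ to $\R^2$ has degree at most $D$. So $\cC_\Omega f(x)$ is at most the average over $U$ of the planar operator $\cC_{\Omega_U}$ acting on $f$ along the plane $x+U\R^2$. By Fubini's theorem and Minkowski's inequality,
\[
\|\cC_\Omega\|_{L^p(\R^d)\to L^p(\R^d)}\le\int_{SO(d)}\|\cC_{\Omega_U}\|_{L^p(\R^2)\to L^p(\R^2)}\,d\mu(U).
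\]
We may assume $q\le2$ in Theorem \ref{thm1}, because $\sigma$ is a probability measure. In view of \eqref{eq:avnorm} and $L^q(S^1)\subset H^1(S^1)$, Theorem \ref{thm1} is a consequence of the planar case of Theorem \ref{thm2}, which we record separately.

\begin{theorem}\label{thm:plane}
If $\Omega\in H^1(S^1)$ has mean zero and $1<p<\infty$, then
\[
\|\cC_\Omega f\|_{L^p(\R^2)}\lesssim_p\|\Omega\|_{H^1}\|f\|_{L^p(\R^2)}.
\]
\end{theorem}

\section{Linear maps and the method of rotations}\label{sec:rot}

We now exploit the invariance of $\cP$ under linear maps. It is used twice: to pass from bounded kernels to $H^1$, and to estimate the oscillating parts of a bounded kernel.

Fix $\chi\in C_c^\infty((1/8,1/2))$ with $0\le\chi\le1$ and $\sum_{k\in\Z}\chi(2^{-k}t)=1$ for $t>0$. For a compactly supported $\omega\in L^1(\R^{d-1})$ define
\[
\cG_\omega f(x)=\sup_{P\in\cP}\ \sup_{k\le l}\left|\sum_{j=k}^l\int_{\R^{d-1}}\omega(a)\int_0^\infty\chi(2^{-j}t)\,e^{iP(t,ta)}f\big(x-(t,ta)\big)\,\frac{dt}{t}\,da\right|.
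\]

\begin{lemma}\label{lem:lin}
Let $1<p<\infty$.
\begin{enumerate}
\item[(a)] The $L^p$ norm of $\cG_\omega$ does not change if $\omega$ is replaced by $r^{1-d}\omega((\cdot-a_0)/r)$, where $r>0$ and $a_0\in\R^{d-1}$.
\item[(b)] Let $\omega$ be supported in $\{|a|\le2\}$, and let $\Omega\,d\sigma$ be the image of $\omega\,da$ under $a\mapsto(1,a)/|(1,a)|$. Then
\[
\big\|\cC_\Omega f-\cG_\omega f\big\|_p\lesssim_p\|\omega\|_1\|f\|_p
\]
whenever one of $\cC_\Omega f$, $\cG_\omega f$ is finite almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by composing $f$ and $P$ with the linear map $(t,y)\mapsto(t,ta_0+ry)$.

In (b), on the ray through $(1,a)$ we have $r=t|(1,a)|$ and $dr/r=dt/t$, with $1\le|(1,a)|\le3$. For each $(\varepsilon,R)$ there is a pair $(k,l)$, and conversely, such that the cut-offs $\one_{\{\varepsilon<r<R\}}$ and $\sum_{j=k}^l\chi(2^{-j}t)$ differ only for $t$ in two intervals of bounded logarithmic length. Hence each operator is at most the other plus a constant times
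\[
\int|\omega(a)|\,\sup_{T>0}\frac1T\int_0^T\big|f\big(x-(t,ta)\big)\big|\,dt\,da .
\]
The one-dimensional maximal theorem finishes the proof.
\end{proof}

Call $\omega$ \emph{normalized} if it is real, has mean zero, is supported in the unit ball and satisfies $|\omega|\le1$.

\begin{lemma}\label{lem:atoms}
Fix $d$ and $p$. If the operators $\cG_\omega$ are bounded on $L^p(\R^d)$ uniformly over normalized $\omega$, then the conclusion of Theorem \ref{thm2} holds for these $d$ and $p$.
\end{lemma}

\begin{proof}
It suffices to bound $\cC_\Omega$ uniformly over real atoms. An atom on a cap of radius greater than $1/2$ is a sum of $O_d(1)$ bounded multiples of atoms on caps of radius $1/2$. To see this, use a partition of unity and move the mean values along chains of overlapping caps.

So, after a rotation, let $\Omega$ be an atom on the cap of radius $r\le1/2$ about the first coordinate vector. The function $\omega$ that corresponds to it in Lemma \ref{lem:lin}(b) has mean zero, is supported in $\{|a|\le2r\}$ and satisfies $|\omega|\lesssim_dr^{1-d}$. A dilation turns $\omega$ into a bounded multiple of a normalized function, and Lemma \ref{lem:lin} applies.
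\end{proof}

\begin{theorem}\label{thm:norm}
Let $d=2$ and $1<p<\infty$. Then $\|\cG_\omega f\|_p\lesssim_p\|f\|_p$ for all normalized $\omega$.
\end{theorem}

This theorem implies both main results. With Lemma \ref{lem:atoms} it gives Theorem \ref{thm:plane}, and hence Theorem \ref{thm1}. Theorem \ref{thm1} and Lemma \ref{lem:lin}(b) then verify the hypothesis of Lemma \ref{lem:atoms} in every dimension, which gives Theorem \ref{thm2}.

From now on $d=2$ and $\omega$ is normalized. Fix a real $\phi\in C_c^\infty((-1,1))$ with integral one. Put $\psi(a)=2\phi(2a)-\phi(a)$ and $\psi^s(a)=2^s\psi(2^sa)$. Then
\begin{equation}\label{eq:dec}
\omega=\omega*\phi+\sum_{s\ge0}\omega_s,\qquad\omega_s=\omega*\psi^s,
\end{equation}
with convergence in $L^1$.

By Theorem A and Lemma \ref{lem:lin}(b), the operators $\cG_\psi$ and $\cG_{\phi'}$ are bounded on $L^p$. Since $\omega$ has mean zero,
\[
\omega*\phi=-\int\omega(b)\int_0^b\phi'(\cdot-u)\,du\,db,\qquad\omega_s=\int\omega(b)\,\psi^s(\cdot-b)\,db .
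\]
Lemma \ref{lem:lin}(a) and Minkowski's inequality therefore give
\begin{equation}\label{eq:unif}
\|\cG_{\omega*\phi}f\|_p+\sup_{s\ge0}\|\cG_{\omega_s}f\|_p\lesssim_p\|f\|_p,\qquad1<p<\infty .
\end{equation}

To obtain decay in $s$ we isolate a property of the kernels. For a bounded, compactly supported $K$ on $\R^2$ let
\begin{align*}
\cC^Kf(x)&=\sup_{P\in\cP}\ \sup_{k\le l}\Big|\sum_{j=k}^lK_j*(e^{-iP}f)(x)\Big|,\\
\Gamma_K(h)&=\sup_{P\in\cP}\left|\int K(z)K(z-h)e^{iP(z)}\,dz\right| .
\end{align*}
Put $\gamma=1/(8D+4)$. For $N\ge2$ we call a real function $K$ \emph{$N$-uniform} if it is supported in $[-1,1]^2$, has Lipschitz constant at most $N$, and satisfies
\begin{equation}\label{eq:uniform}
|K|\le1,\qquad\int K=0,\qquad\int\Gamma_K(h)\,dh\le N^{-\gamma}.
\end{equation}

\begin{pro}\label{pro:uniform}
Let $s\ge1$, $N=2^s$ and $K(t,y)=\chi(t)t^{-2}\omega_s(y/t)$. Then $\cG_{\omega_s}=\cC^K$, and $cK$ is $N$-uniform for a constant $c\gtrsim1$.
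\end{pro}

The proof is a computation with oscillatory integrals and is given in the Appendix. The core of the paper is the next estimate.

\begin{theorem}\label{thm:key}
Let $\delta=\gamma/25$. There is a constant $C\lesssim1$ such that
\[
\big|\{\cC^Kf>CN^{-\delta}\}\big|\le CN^{-\delta}\|f\|_2^2
\]
for every $N$-uniform $K$ and every $f\in L^2(\R^2)$ with $|f|\le1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:norm}, assuming Theorem \ref{thm:key}]
Let $s\ge1$, $N=2^s$, let $F$ have finite measure, and put $u=\cG_{\omega_s}\one_F$. By Proposition \ref{pro:uniform} and Theorem \ref{thm:key} we have $u\lesssim N^{-\delta}$ outside a set $Z$ with $|Z|\lesssim N^{-\delta}|F|$. For $1<r<p$, H\"older's inequality and \eqref{eq:unif} give
\[
\|u\|_p^p\lesssim_pN^{-\delta(p-r)}\|u\|_r^r+|Z|^{1/2}\|u\|_{2p}^p\lesssim_{p,r}\big(N^{-\delta(p-r)}+N^{-\delta/2}\big)|F| .
\]
Thus $\cG_{\omega_s}$ is of restricted type $(p,p)$ for every $1<p<\infty$, with a constant that decays like a power of $N$. We apply the Marcinkiewicz theorem for restricted types \cite[Chapter V, \S3]{StW} to the linearizations of $\cG_{\omega_s}$ and obtain
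\[
\|\cG_{\omega_s}f\|_p\lesssim_p2^{-\delta(p)s}\|f\|_p\qquad\text{for some }\delta(p)>0 .
\]
Summing over $s$ in \eqref{eq:dec}, and using \eqref{eq:unif} for the first two terms, completes the proof.
\end{proof}

\section{Factorization and estimates for one phase}\label{sec:fa}

In this section and the next, $K$ is a fixed $N$-uniform kernel. We put
\[
\eta=N^{-\gamma/2},\qquad\beta=N^{-\gamma/24},
\]
and let $m$ be the least integer with $2^m\ge N^2$. Note that $N^{-1}\le\eta\le\beta$, $m\lesssim\log N$ and $\|K\|_1\le4$. For $P\in\cP$,
\begin{equation}\label{eq:small}
\left|\int Ke^{iP}\right|^2=\iint K(z)K(z-h)\,e^{i(P(z)-P(z-h))}\,dz\,dh\le\int\Gamma_K\le\eta^2 .
\end{equation}

\subsection{Two $L^2$ estimates}
We begin with the operators
\[
T^*g=\sup_{k\le l}\Big|\sum_{j=k}^lK_j*g\Big|,\qquad Sf=\sup_{k\in\Z}\ \sup_{P\in\cP}\big|K_k*(e^{-iP}f)\big| .
\]
The first has many scales and no phase. The second has all phases but one scale at a time.

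\begin{lemma}\label{lem:T}
We have $\|T^*g\|_2\lesssim\beta\|g\|_2$.
\end{lemma}

\begin{proof}
Cancellation, \eqref{eq:small} and the Lipschitz bound give $|\widehat K(\xi)|\lesssim\min(|\xi|,\eta,N/|\xi|)$. Hence
\[
\sum_{j\in\Z}|\widehat K(2^j\xi)|\lesssim A:=\eta\log N\lesssim1 .
\]
So $Tg=\sum_jK_j*g$ and $T^kg=\sum_{j\ge k}K_j*g$ converge in $L^2$, and $\|Tg\|_2\lesssim A\|g\|_2$.

Let $M^k$ be the Gaussian average with symbol $e^{-r^2}$, where $r=2^k|\xi|$, and factor
\[
T^k=M^kT+E^k .
\]
The symbol of $E^k$ is
\[
(1-e^{-r^2})\sum_{j\ge k}\widehat K(2^j\xi)-e^{-r^2}\sum_{j<k}\widehat K(2^j\xi)=O\big(\min(A,r,N/r)\big).
\]
The sum over $k$ of the squared moduli of these symbols is $O(A^2\log N)$. Since
\[
T^*g\le2\sup_k|T^kg|\lesssim M(Tg)+\Big(\sum_k|E^kg|^2\Big)^{1/2},
\]
we get $\|T^*g\|_2\lesssim\eta(\log N)^{3/2}\|g\|_2\lesssim\beta\|g\|_2$.
\end{proof}

\begin{lemma}\label{lem:S}
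We have $\|Sf\|_2^2\lesssim\beta^4\log N\,\|f\|_2^2$.
\end{lemma}

\begin{proof}
At the cost of a factor $m$ we restrict $k$ to one residue class modulo $m$. It then suffices to consider
\[
Lf(x)=K_{k(x)}*(e^{-iP_x}f)(x),
\]
where $k(x)$ and $P_x$ are measurable and take finitely many values. With $k=k(x)$ and $k'=k(x')$, the kernel of $LL^*$ is
\[
H(x,x')=\int K_k(x-y)K_{k'}(x'-y)\,e^{i(P_{x'}-P_x)(y)}\,dy .
\]
If $k'=k$, then $|H(x,x')|\le(\Gamma_K)_k(x-x')$.

If $k'<k$, then $k'\le k-m$, and $H(x,x')=0$ unless $x'\in B_{k+1}(x)$. Replacing $K_k(x-y)$ by $K_k(x-x')$ causes an error $O(2^{-2k}N2^{-m})$. What remains is at most $2^{-2k}\eta$ by \eqref{eq:small}.

In both cases $|H(x,x')|\le\Psi_k(x-x')$, where $\Psi=\Gamma_K+C\eta\one_{[-2,2]^2}$. This function is supported in $[-2,2]^2$, is $O(1)$, and has integral $O(\eta)$. Hence $\|\Psi\|_3\lesssim\eta^{1/3}$. By the symmetry of $|H|$ and H\"older's inequality,
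\[
|\langle LL^*g,g\rangle|\le2\int|g|\,\sup_k\Psi_k*|g|\lesssim\eta^{1/3}\int|g|\,\big(M|g|^{3/2}\big)^{2/3}\lesssim\eta^{1/3}\|g\|_2^2 .
\]
Finally, $\eta^{1/3}=\beta^4$.
\end{proof}

\subsection{Exponential estimates}
The next lemma is of John--Nirenberg type. It says that a long sum is very rarely large at points where all of its terms are small.

\begin{lemma}\label{lem:JN}
Let $|g|\le1$, $b\ge\beta$, $\lambda\in\N$, and let $Q_0$ be a dyadic square. There is a set $Z\subset Q_0$ with $|Z|\le2^{-\lambda}|Q_0|$ and the following property. If $x\in Q_0\setminus Z$ and $\sup_j|K_j*g(x)|\le b$, then
\[
\Big|\sum_{j=k}^lK_j*g(x)\Big|\lesssim\lambda b\log N\qquad\text{whenever }2^k\le2^l\le\ell(Q_0).
\]
\end{lemma}

\begin{proof}
Write $v_j=K_j*g$ and $V_l=\sup_{k\le l}|\sum_{j=k}^lv_j|$. Let $Q$ be a dyadic square of side $2^l$. On $Q$ we have $V_l\le T^*(g\one_{3Q})$. So by Lemma \ref{lem:T} there is $C_1\lesssim1$ with
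\[
|\{x\in Q:V_l(x)>C_1b\}|\le|Q|/2 .
\]

Consider the dyadic squares $Q'\subset Q$, of side $2^{l'}\le2^{l-m}$, such that
\[
\Big|\sum_{j=l'+m}^lv_j\Big|>(C_1+12)b\quad\text{at some point of }Q'.
\]
Call the maximal ones the successors of $Q$. Since $|\nabla v_j|\le4N2^{-j}$, the sum above oscillates on $Q'$ by at most $12N2^{-m}\le12b$. Hence every successor lies in $\{V_l>C_1b\}$, and the successors cover at most half of $Q$.

Let $x\in Q$ satisfy $\sup_j|v_j(x)|\le b$. If $x$ lies in no successor, then $V_l(x)\le(C_1+12)b$. Suppose that $x$ lies in a successor of side $2^{l'}$. By maximality, $|\sum_{j=k}^lv_j(x)|\le(C_1+12)b$ for all $k>l'+m$. The $m$ terms with $l'<j\le l'+m$ contribute at most $mb$. Thus
\[
V_l(x)\le(C_1+12+m)b+V_{l'}(x).
\]

Start from $Q_0$, of side $2^{k_0}$, and let $Z$ be the union of the successors of generation $\lambda$. Then $|Z|\le2^{-\lambda}|Q_0|$, and $V_{k_0}(x)\le\lambda(C_1+12+m)b$ for $x$ as in the statement. Each sum in the statement is at most $2V_{k_0}(x)$.
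\end{proof}

By monotone convergence, in Theorem \ref{thm:key} we may restrict all scales to $[-k_*,k_*]$, provided that no estimate depends on $k_*$. Fix $k_*$, and let $\cD$ be the family of dyadic squares of side $2^k$ with $|k|\le k_*$. The second exponential estimate gains from the smallness of the local coefficients $[g]_L$.

\begin{lemma}\label{lem:coef}
Let $g\in L^\infty(\R^2)$, $\kappa>0$, $\lambda\in\N$ and $Q_0\in\cD$. There is a set $Z\subset Q_0$ with $|Z|\lesssim2^{-\lambda}|Q_0|$ and the following property. Let $x\in Q_0\setminus Z$ and $2^{-k_*}\le2^k\le2^l\le\ell(Q_0)$, and suppose that
\begin{equation}\label{eq:hyp}
[g]_L\le\kappa\quad\text{for all }L\in\cD\text{ with }\ell(L)\ge2^k\text{ and }x\in5L .
\end{equation}
Then $|\sum_{j=k}^lK_j*g(x)|\lesssim\lambda N\kappa$.
\end{lemma}

\begin{proof}
Call $L\in\cD$ bad if $[g]_L>\kappa$. If one of the nine squares of side $\ell(Q_0)$ that form $3Q_0$ is bad, then \eqref{eq:hyp} never holds and there is nothing to prove. Assume that none of them is bad.

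Among the squares of $\cD$ contained in these nine, consider those that have a bad child or have side $2^{-k_*}$. Let $\cL$ consist of the maximal ones. They partition $3Q_0$, and by maximality none of them is bad. So
\[
h=\sum_{L\in\cL}\langle g\rangle_L\one_L
\]
satisfies $|h|\le\kappa$. Lemma \ref{lem:JN}, applied to $h/\kappa$ with $b=4$, gives
\[
\Big|\sum_{j=k}^lK_j*h\Big|\lesssim\lambda\kappa\log N
\]
for all admissible $k,l$, outside a subset of $Q_0$ of measure at most $2^{-\lambda}|Q_0|$.

We turn to $g-h$. Assume \eqref{eq:hyp}, let $k\le j\le l$, and let $L\in\cL$ meet $B_j(x)$. Then $\ell(L)\le2^j$. Otherwise $L$ would have a bad child $L'$ with $\ell(L')\ge2^j$ and $x\in5L'$, contrary to \eqref{eq:hyp}. The function $y\mapsto K_j(x-y)-\langle K_j(x-\cdot)\rangle_L$ is $2N2^{-3j}\ell(L)$ times a test function for $L$. Therefore
\[
\big|K_j*((g-h)\one_L)(x)\big|=\left|\int_L\big(K_j(x-y)-\langle K_j(x-\cdot)\rangle_L\big)g(y)\,dy\right|\le2N\kappa\,2^{-3j}\ell(L)^3 .
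\]
Only those $j$ with $2^j\gtrsim\ell(L)+\dist(x,L)$ occur. Summing over $j$ and $L$, we obtain
\[
\Big|\sum_{j=k}^lK_j*(g-h)(x)\Big|\lesssim N\kappa\,\Delta(x),\qquad\Delta(x)=\sum_{L\in\cL}\Big(1+\frac{\dist(x,L)}{\ell(L)}\Big)^{-3}.
\]

For $p\ge2$ and $w\ge0$,
\[
\int\Delta w\lesssim\sum_{L\in\cL}|L|\inf_LMw\le\int_{3Q_0}Mw\lesssim p\,|Q_0|^{1/p}\|w\|_{p'} .
\]
Hence $\|\Delta\|_p\lesssim p|Q_0|^{1/p}$. Chebyshev's inequality with $p=\lambda+1$ shows that $\Delta\lesssim\lambda$ outside a set of measure at most $2^{-\lambda}|Q_0|$. We let $Z$ be the union of the two exceptional sets.
\end{proof}

\section{Restriction to finitely many phases}\label{sec:re}

Fix $f\in L^2(\R^2)$ with $|f|\le1$. We first select the phases with which $f$ correlates. We then show that an arbitrary phase can be replaced, on successive ranges of scales, by selected ones.

\subsection{Selection of phases}

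\begin{lemma}\label{lem:sel}
For each $n\in\N$ there are a countable family $\cT_n\subset\cD\times\cP$ and a set $Z_n\subset\R^2$ with
\begin{equation}\label{eq:count}
\sum_{(Q,\Theta)\in\cT_n}|Q|\lesssim4^n\|f\|_2^2,\qquad|Z_n|\lesssim2^{-n}\|f\|_2^2,
\end{equation}
and with the following property. If $x\notin Z_n$, $L\in\cD$, $x\in5L$, $P\in\cP$ and $[e^{-iP}f]_L>2^{-n}$, then there is $(Q,\Theta)\in\cT_n$ with $L\subset Q$ and $\|P-\Theta\|_L\le8^{nD}$.
\end{lemma}

\begin{proof}
We treat the squares $L\in\cD$ generation by generation, starting with the largest. At any moment, the list of $L$ consists of the pairs $(Q,\Theta)$ selected so far for which $Q\supset L$. Suppose that this list has fewer than $8^n$ members and that some $P\in\cP$ satisfies
\[
[e^{-iP}f]_L>2^{-n},\qquad\|P-\Theta\|_L>8^{nD}\quad\text{for all }(Q,\Theta)\text{ in the list}.
\]
Then we select $(L,P)$ and repeat. Otherwise we are done with $L$.

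Call $L$ full if its list ends with $8^n$ members. Let $\cT_n$ be the family of selected pairs, and let $Z_n$ be the union of the squares $5L$ over all full $L$. If $x\in5L\setminus Z_n$, then $L$ is not full, so the last assertion of the lemma holds by construction.

For $\tau=(Q,\Theta)\in\cT_n$ choose a test function $\varphi_\tau$ for $Q$ such that $\Phi_\tau=\one_Q\varphi_\tau e^{i\Theta}$ satisfies $\int f\,\overline{\Phi_\tau}\ge2^{-n}|Q|$. Suppose that $\tau'=(Q',\Theta')$ was selected before $\tau$ and that $Q'$ meets $Q$. Then $\tau'$ was in the list of $Q$ when $\tau$ was selected. So there are fewer than $8^n$ such pairs $\tau'$, and each has $Q'\supset Q$ and $\|\Theta-\Theta'\|_Q>8^{nD}$. Since $\frac12\varphi_\tau\overline{\varphi_{\tau'}}$ is a test function for $Q$, \eqref{eq:vdc} gives
\[
|\langle\Phi_\tau,\Phi_{\tau'}\rangle|\lesssim8^{-n}|Q| .
\]
It follows that $\|\sum\Phi_\tau\|_2^2\lesssim\sum|Q|$ for every finite subfamily of $\cT_n$. Hence
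\[
2^{-n}\sum|Q|\le\|f\|_2\Big\|\sum\Phi_\tau\Big\|_2\lesssim\|f\|_2\Big(\sum|Q|\Big)^{1/2},
\]
which is the first bound in \eqref{eq:count}.

On a full square we have $\sum_{(Q,\Theta)\in\cT_n}\one_Q\ge8^n$. So the union of the full squares has measure $O(2^{-n}\|f\|_2^2)$. Passing to the maximal full squares gives the second bound.
\end{proof}

By \eqref{eq:poly} there is $C_0\ge1$ such that $\|P\|_{x,k}\le C_0\|P\|_L$ whenever $\ell(L)=2^k$ and $x\in5L$. Put $\rho_n=2C_08^{nD}$. If $\ell(L)=2^k$, the pair given by Lemma \ref{lem:sel} then satisfies
\begin{equation}\label{eq:near}
x\in5Q,\qquad\ell(Q)\ge2^k,\qquad\|P-\Theta\|_{x,k}\le\rho_n/2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:key}}
For $n\ge m$ let $\cT_{\le n}=\cT_m\cup\dots\cup\cT_n$. This family also obeys the first bound in \eqref{eq:count}. For $Q\in\cD$, by a neighbour of $Q$ we mean one of the $25$ dyadic squares of side $\ell(Q)$ that form $5Q$.

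Let $Z$ be the union of the following sets:
\begin{enumerate}
\item[(i)] the set $\{Sf>\beta\}$, the sets $Z_n$ for $n\ge m$, and the boundaries of all dyadic squares;
\item[(ii)] for each $(Q,\Theta)\in\cT_m$ and each neighbour $Q_0$ of $Q$, the set from Lemma \ref{lem:JN} with $g=e^{-i\Theta}f$, $b=\beta$ and $\lambda=3m$;
\item[(iii)] for each $n>m$, each $(Q,\Theta)\in\cT_{\le n}$ and each neighbour $Q_0$ of $Q$, the set from Lemma \ref{lem:coef} with $g=e^{-i\Theta}f$, $\kappa=2^{1-n}$ and $\lambda=3n$.
\end{enumerate}
By Lemma \ref{lem:S} and \eqref{eq:count},
\[
|Z|\lesssim\Big(\beta^2\log N+\sum_{n\ge m}\big(2^{-n}+4^n8^{-n}\big)\Big)\|f\|_2^2\lesssim N^{-\delta}\|f\|_2^2 .
\]

Fix $x\notin Z$, a phase $P\in\cP$ and an interval of integers $J\subset[-k_*,k_*]$. Write $u_k^P=K_k*(e^{-iP}f)(x)$. We will show that
\begin{equation}\label{eq:goal}
\Big|\sum_{k\in J}u_k^P\Big|\lesssim\beta(\log N)^2 .
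\end{equation}
As $\beta(\log N)^2\lesssim N^{-\delta}$, this proves the theorem.

\medskip
\noindent\emph{Splitting the scales.} For $n\ge m$ let $k_n$ be the largest $k\in[-k_*,k_*]$ for which some $(Q,\Theta)\in\cT_{\le n}$ satisfies
\begin{equation}\label{eq:kn}
x\in5Q,\qquad\ell(Q)\ge2^k,\qquad\|P-\Theta\|_{x,k}\le\rho_n .
\end{equation}
If there is no such $k$, put $k_n=-k_*-1$. The sequence $k_n$ is nondecreasing.

Let $k_n<k\le k_*$. The square $B_k(x)$ is covered by nine squares $L\in\cD$ of side $2^k$, each with $x\in5L$. By \eqref{eq:near} and the maximality of $k_n$, all of them satisfy $[e^{-iP}f]_L\le2^{-n}$. Since $y\mapsto N^{-1}K(2^{-k}(x-y))$ is a test function for each of them,
\begin{equation}\label{eq:term}
|u_k^P|\le9N2^{-n}\qquad\text{for }k_n<k\le k_* .
\end{equation}
In particular $u_k^P=0$ if $k$ exceeds every $k_n$. So it suffices to sum over the intervals
\[
J_m=J\cap(-\infty,k_m],\qquad J_n=J\cap(k_{n-1},k_n]\quad(n>m).
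\]

\medskip
\noindent\emph{Changing the phase.} Let $n\ge m$ with $J_n\ne\emptyset$, and let $(Q,\Theta)$ satisfy \eqref{eq:kn} with $k=k_n$. By \eqref{eq:poly} there is an integer $m_n\ge0$ with $m_n\lesssim n$ such that
\begin{equation}\label{eq:close}
\sum_{k\le k_n-m_n}\|P-\Theta\|_{x,k}\le2^{-n}.
\end{equation}
Put $J_n'=J_n\cap(-\infty,k_n-m_n]$. Since $|f|\le1$ and $\|K\|_1\le4$,
\[
\big|e^{iP(x)}u_k^P-e^{i\Theta(x)}u_k^\Theta\big|\le4\|P-\Theta\|_{x,k}.
\]
Consequently
\begin{equation}\label{eq:three}
\Big|\sum_{k\in J_n}u_k^P\Big|\le m_n\max_{k\in J_n}|u_k^P|+4\cdot2^{-n}+\Big|\sum_{k\in J_n'}u_k^\Theta\Big| .
\end{equation}
Note that $x$ lies in a neighbour $Q_0$ of $Q$, and that $2^k\le\ell(Q_0)$ for all $k\in J_n$.

\medskip
\noindent\emph{The case $n=m$.} All the numbers $|u_k^P|$ and $|u_k^\Theta|$ are at most $Sf(x)\le\beta$. By (ii) and Lemma \ref{lem:JN}, the last term in \eqref{eq:three} is $O(m\beta\log N)$. So the sum over $J_m$ is $O(\beta(\log N)^2)$.

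\medskip
\noindent\emph{The case $n>m$.} By \eqref{eq:term} with $n-1$ in place of $n$, the first term in \eqref{eq:three} is $O(nN2^{-n})$. Suppose that $J_n'\ne\emptyset$ and let $k=\min J_n'$. We claim that \eqref{eq:hyp} holds for $g=e^{-i\Theta}f$ and $\kappa=2^{1-n}$.

If not, there is $L\in\cD$ of side $2^j\ge2^k$ with $x\in5L$ and $[e^{-i\Theta}f]_L>2^{-(n-1)}$. Lemma \ref{lem:sel} and \eqref{eq:near} give $(Q',\Theta')\in\cT_{n-1}$ with $x\in5Q'$, $\ell(Q')\ge2^k$ and
\[
\|\Theta-\Theta'\|_{x,k}\le\|\Theta-\Theta'\|_{x,j}\le\rho_{n-1}/2 .
\]
By \eqref{eq:close} we also have $\|P-\Theta\|_{x,k}\le1\le\rho_{n-1}/2$. Hence $\|P-\Theta'\|_{x,k}\le\rho_{n-1}$, and so $k\le k_{n-1}$. This contradicts $k\in J_n$ and proves the claim.

By (iii) and Lemma \ref{lem:coef}, the last term in \eqref{eq:three} is therefore $O(nN2^{-n})$ as well.

\medskip
Adding the estimates, and recalling that $2^m\ge N^2$, we get
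\[
\Big|\sum_{k\in J}u_k^P\Big|\lesssim\beta(\log N)^2+\sum_{n>m}nN2^{-n}\lesssim\beta(\log N)^2+N^{-1}\log N .
\]
This is \eqref{eq:goal}, and Theorem \ref{thm:key} follows. \qed

\section{Appendix}

The proof of Proposition \ref{pro:uniform} rests on a one-dimensional estimate of Stein--Wainger type for rational phases. Put $A(u)=\chi(1/u)$ for $u>0$ and $A(u)=0$ otherwise, so that $A$ is smooth and supported in $[2,8]$. For $\lambda\in\R^D$ let
\[
\Phi_\lambda(u)=\sum_{j=1}^D\lambda_ju^{-j}.
\]

\begin{lemma}\label{lem:rat}
For $\Lambda\ge1$ and $w\in L^2(\R)$,
\[
\left\|\sup_{|\lambda|>\Lambda}\left|\int w(\cdot+u)A(u)e^{i\Phi_\lambda(u)}\,du\right|\right\|_{L^2(\R)}\lesssim\Lambda^{-1/(4D+2)}\|w\|_{L^2(\R)} .
\]
\end{lemma}

\begin{proof}
Linearize the supremum and compose the resulting operator with its adjoint. At two points with difference $v\ne0$, the kernel of the composition is
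\[
I=\int A(u)A(u+v)\,e^{i(\Phi_\lambda(u)-\Phi_{\lambda'}(u+v))}\,du,
\]
where $|\lambda|>\Lambda$. It vanishes unless $|v|\le6$.

Let $W_\lambda(u)=\sum_{j=1}^Dj\lambda_ju^{D-j}$. The derivative of the phase equals $-W(u)u^{-D-1}(u+v)^{-D-1}$, where
\[
W(u)=(u+v)^{D+1}W_\lambda(u)-u^{D+1}W_{\lambda'}(u+v)
\]
is a polynomial of degree at most $2D$. Write $\|W\|$ for the largest modulus of its coefficients.

The polynomial $W_\lambda$ is the Taylor polynomial of degree $D-1$ of $W(u)(u+v)^{-D-1}$ at $u=0$. The Taylor coefficients of $(u+v)^{-D-1}$ up to that order are $O(|v|^{-2D})$. Therefore
\[
\|W\|\gtrsim\Lambda|v|^{2D},
\]
whatever $\lambda'$ is.

Let $\mu=\|W\|^{1/(2D+1)}$. By the Remez inequality, the set $\{u\in[2,8]:|W(u)|\le\mu\}$ has measure $O((\mu/\|W\|)^{1/(2D)})=O(1/\mu)$. The rest of the interval where $u,u+v\in[2,8]$ splits into $O(1)$ intervals on which the derivative of the phase is monotone and has modulus $\gtrsim\mu$. By van der Corput's lemma these contribute $O(1/\mu)$. Thus
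\[
|I|\lesssim\Lambda^{-1/(2D+1)}|v|^{-2D/(2D+1)}\one_{\{|v|\le6\}} .
\]
The right-hand side has integral $O(\Lambda^{-1/(2D+1)})$ in $v$, and Schur's test gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:uniform}]
The identity $\cG_{\omega_s}=\cC^K$ follows from the substitution $y=ta$ and the invariance of $\cP$ under translations and reflections.

The function $\omega_s$ is supported in $[-2,2]$, has mean zero, and satisfies $|\omega_s|\lesssim1$ and $|\omega_s'|\lesssim N$. Hence $K$ is supported in $[-1,1]^2$, has mean zero, and satisfies $|K|\lesssim1$ and $|\nabla K|\lesssim N$. Since $\psi$ has a compactly supported primitive, we also have
\begin{equation}\label{eq:G}
\omega_s=N^{-1}G'\qquad\text{with }|G|\lesssim1 .
\end{equation}
It remains to prove that $\int\Gamma_K\lesssim N^{-\gamma}$.

We restrict $K$ to lines. Let
\[
X(a,c)=\sup_p\left|\int K(\tau,a\tau+c)\,e^{ip(\tau)}\,d\tau\right|,
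\]
where $p$ runs over real polynomials of one variable of degree at most $D$. Integrating along rays from the origin gives
\[
\int K(z)K(z-h)e^{iP(z)}\,dz=\int\omega_s(a)\int\frac{\chi(t)}{t}\,K(t-h_1,ta-h_2)\,e^{iP(t,ta)}\,dt\,da .
\]
The function $\chi(t)/t$ has an integrable Fourier transform, and linear phases can be absorbed in $p$. Hence
\[
\Gamma_K(h)\lesssim\int_{-2}^2X(a,ah_1-h_2)\,da .
\]
Moreover, $\Gamma_K(h)=0$ for $|h_1|>1$, and $X(a,c)=0$ if $|a|\le2$ and $|c|>2$. It follows that
\begin{equation}\label{eq:GX}
\int\Gamma_K(h)\,dh\lesssim\int_{-2}^2\int_{-2}^2X(a,c)\,da\,dc .
\end{equation}

The substitution $\tau=1/u$ shows that
\[
X(a,c)=\sup_{\lambda\in\R^D}\left|\int\omega_s(a+cu)A(u)e^{i\Phi_\lambda(u)}\,du\right| .
\]
Fix $c\ne0$ and put $\Lambda=N^{1/2}$. For $|\lambda|\le\Lambda$, integration by parts using \eqref{eq:G}, together with the trivial bound, shows that the last integral is $O(\min(1,N^{-1/2}|c|^{-1}))$.

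For $|\lambda|>\Lambda$ we apply Lemma \ref{lem:rat} to $w(\alpha)=\omega_s(c\alpha)$ and substitute $a=c\alpha$. The supremum over these $\lambda$ then has $L^2(da)$ norm $O(N^{-\gamma}\|\omega_s\|_2)=O(N^{-\gamma})$, uniformly in $c$.

Inserting both bounds in \eqref{eq:GX}, we conclude that
\[
\int\Gamma_K(h)\,dh\lesssim N^{-1/2}\log N+N^{-\gamma}\lesssim N^{-\gamma}. \qedhere
\]
\end{proof}

\end{document}
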